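\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\hD}{\widehat D}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\sS}{\mathsf S}
\newcommand{\reg}{X_{\mathrm{reg}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Stability of Friedrich's inequality in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed spin manifold with scalar curvature at least $n(n-1)$, every Dirac eigenvalue has modulus at least $n/2$, and equality forces the metric to be Einstein. We prove that this theorem of Friedrich is stable, with no further geometric assumption. An almost extremal manifold contains a region with relatively small boundary and volume at most $|S^n|+o(1)$. Unless this region collapses, it is $C^0$-close, outside a set of small volume, to an Einstein space with a Killing spinor and singularities of codimension at least four. This solves a map-free version of Gromov's spherical stability problem.
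\end{abstract}

\maketitle

\section{Introduction}

Stability theorems for scalar curvature usually compare a manifold with a model that is known in advance. The model is Euclidean space in the work of C.~Dong and A.~Song \cite{DS}. It is the round sphere in the solutions of M.~Gromov's \emph{spherical stability problem} \cite{Gromov} by B.~Allen, E.~Bryden and D.~Kazaras \cite{ABK} and by S.~Hirsch and Y.~Zhang \cite{HZ}. In these two papers a map to the sphere is part of the hypothesis, as it is in Llarull's theorem \cite{Llarull}.

Behind Llarull's theorem lies a rigidity statement that involves no map. Let $\lambda(M)$ be the smallest modulus of an eigenvalue of the Dirac operator. T.~Friedrich \cite{Friedrich} proved that $R_g\ge n(n-1)$ implies $\lambda(M)\ge n/2$, and that in the case of equality $M$ carries a Killing spinor and is Einstein. Extending work of M.~Herzlich \cite{Herzlich}, C.~B\"ar \cite{Baer2} showed that a distance non-increasing map $M\to S^n$ of non-zero degree forces $\lambda(M)\le n/2$. Friedrich's inequality has many more extremals than Llarull's. They include all simply connected Sasaki--Einstein manifolds, strictly nearly K\"ahler $6$-manifolds and nearly parallel $G_2$-manifolds \cite{Baer1}. We show that it is stable.

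\begin{theorem}\label{main}
Let $(M_i^n,g_i)$, $n\ge3$, be closed connected spin manifolds with
\[
R_{g_i}\ge n(n-1)\qquad\text{and}\qquad \lambda(M_i)\to \tfrac n2 .
\]
After passing to a subsequence, there are non-empty smooth open sets $\Omega_i\subset M_i$ with
\[
|\partial\Omega_i|/|\Omega_i|\to0\qquad\text{and}\qquad |\Omega_i|\to \mathsf v\in[0,|S^n|].
\]
If $\mathsf v>0$, there is a compact non-collapsed $\mathrm{RCD}(n-1,n)$ space $X$ with $\Hn(X)=\mathsf v$ such that:
\begin{enumerate}
\item Outside a closed set of Hausdorff dimension at most $n-4$, empty if $n=3$, the space $X$ is a smooth spin manifold $(\reg,g)$ with a Killing spinor and $\operatorname{Ric}_g=(n-1)g$.
\item There are open sets $\mathcal G_i\subset\Omega_i$ and smooth embeddings $F_i:\mathcal G_i\to\reg$ with
\[
\sup_{\mathcal G_i}|g_i-F_i^*g|_{g_i}+|\Omega_i\setminus\mathcal G_i|+\Hn\big(X\setminus F_i(\mathcal G_i)\big)\to0 .
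\]
\end{enumerate}
If $\mathsf v=|S^n|$, then $X$ is the round sphere.
\end{theorem}

Nothing is assumed about the Ricci curvature, volume, diameter, topology or Sobolev constants of $M_i$. By scaling, one may replace $n(n-1)$ by $n(n-1)-\varepsilon_i$ with $\varepsilon_i\to0$. The closest earlier results are the pinching theorems of B.~Ammann and C.~Sprouse \cite{AS} and S.~Roos \cite{Roos}, which assume two-sided curvature bounds and a diameter bound. Cutting along a hypersurface of small area follows \cite{DS,HZ}.

\begin{remark}
The form of the conclusion is dictated by examples. One can attach arbitrarily large pieces along thin necks, and shorten distances by thin tunnels, cf.\ \cite{GL,Sweeney}. So $M_i\setminus\Omega_i$ cannot be controlled, and the $M_i$ need not converge to $X$ in the Gromov--Hausdorff sense. Lens spaces show that $\mathsf v=0$ occurs. Finally, in even dimensions other than six the only smooth extremal is the round sphere \cite{Baer1}, but this statement is \emph{not} stable: Proposition \ref{example} gives almost extremal $4$-manifolds that degenerate to the suspension of $\R P^3$.
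\end{remark}

There is a limit with positive Ricci curvature even when the regions collapse. We write $P_t$ for heat semigroups and put $\mu_i=dV_{g_i}/|\Omega_i|$.

\begin{theorem}\label{rcd}
In Theorem \ref{main}, for any value of $\mathsf v$, there are a compact $\mathrm{RCD}(n-1,n)$ probability space $(X,d,\mu)$ and Borel maps $F_i:\Omega_i\to X$ such that $(F_i)_*\mu_i\rightharpoonup\mu$ and
\[
\big\|P_t(1_{\Omega_i}\,w\circ F_i)-1_{\Omega_i}(P_tw)\circ F_i\big\|_{L^2(\mu_i)}\to0\qquad\text{for all }w\in C(X),\ t>0 .
\]
The space $X$ has essential dimension $n$ if and only if $\mathsf v>0$. In that case it is the space in Theorem \ref{main}, and the maps $F_i$ extend the embeddings given there.
\end{theorem}

\subsection{Controlling all of $M$}

Under a bound on the Poincar\'e constant, as considered in \cite{HZ}, the region $\Omega_i$ fills the manifold. We obtain Bishop's volume inequality without any assumption on the Ricci curvature.

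\begin{theorem}\label{bishop}
Suppose in addition that the first non-zero Laplace eigenvalues of $M_i$ are bounded away from zero. Then $|\Omega_i|/|M_i|\to1$. In particular,
\[
\limsup_{i\to\infty}|M_i|\le|S^n|,
\]
and if $|M_i|\to|S^n|$, then $X$ is the round sphere.
\end{theorem}

Our results are qualitative. They give no rate, and they do not contain the theorem of \cite{HZ} for maps that are only area non-increasing.

The proofs rest on two inequalities that use only the scalar curvature bound. The first, \eqref{LY}, is a spinorial version of the integrated Li--Yau inequality \cite{LY}. It lets the heat kernel select $\Omega_i$, and it replaces the missing gradient estimates. The second, \eqref{green}, compares the Green's functions of the Dirac and Laplace operators. It rules out volume hidden in fine topology.

Several other ideas are borrowed. Limits of heat flows go back to \cite{KK,KS}, and limits under scalar curvature and entropy bounds are studied in \cite{LNN}. The comparison of Green's functions rests on the mechanism of Hijazi's inequality \cite{Hijazi,CGH}. We exclude cones by holonomy as in \cite{CCT}, and we obtain multiplicity one from Allard's strong constancy lemma \cite{Allard}.

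\section{Heat kernels and almost Killing spinors}

Throughout this section, $(M^n,g)$ is a closed connected spin manifold with $R_g\ge n(n-1)$.

\subsection{Definitions and preliminaries}

We write $\langle\cdot,\cdot\rangle$ for the real part of the inner product of spinors. Clifford multiplication is skew and satisfies $Y\cdot Y=-|Y|^2$. After possibly reversing its sign, $\lambda(M)$ is an eigenvalue of the Dirac operator $D$. Put
\[
\hn_Y=\nabla_Y+\tfrac12Y\cdot{},\qquad \hD=\sum_je_j\cdot\hn_{e_j}=D-\tfrac n2,\qquad V=\tfrac14\big(R_g-n(n-1)\big)\ge0 .
\]
The connection $\hn$ is metric, and its non-zero parallel sections are the \emph{Killing spinors}. We have $|\hD\psi|^2\le n|\hn\psi|^2$, and the Lichnerowicz formula becomes
\begin{equation}\label{L}
L:=\hn^*\hn+V=\hD(\hD+n-1)=D(D-1)-\tfrac{n(n-2)}4 .
\end{equation}
By Friedrich's inequality, the spectrum of $\hD$ lies in $(-\infty,-n]\cup[0,\infty)$. Let $Q(\psi)=\int|\hn\psi|^2+V|\psi|^2$ and $H_t=e^{-tL}$. Kato's inequality gives $|H_t(x,y)|\le p_t(x,y)$, where $p_t$ is the kernel of $P_t=e^{t\Delta}$.

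On $\mathrm{RCD}$ spaces we freely use doubling, the Poincar\'e inequality, cutoff functions with bounded Laplacian, and the second order calculus of \cite{Gigli}. We also need the following results.

\begin{itemize}
\item[(R1)] Let $\mu$ be a probability measure of full support on a compact metrizable space $X$. Let $\cE$ be a strongly local Dirichlet form on $L^2(\mu)$ with carr\'e du champ $\Gamma$ and $P_t1=1$. Suppose that every bounded $w$ with $\Gamma(w)\le1$ has a continuous representative, that $d(x,y)=\sup_{\Gamma(w)\le1}|w(x)-w(y)|$ induces the topology, and that the Bakry--\'Emery condition $\mathrm{BE}(n-1,n)$ holds. Then $(X,d,\mu)$ is an $\mathrm{RCD}(n-1,n)$ space with energy $\cE$. See \cite[Theorem 1.1]{AGS} and \cite{EKS,CM}.

\item[(R2)] Unless it is a point, such a space has an essential dimension $k\in\{1,\dots,n\}$, which is the rank of its tangent module. At almost every $p$ the tangent cone is $\R^k$, and $\mu(B_r(p))/r^k$ has a positive finite limit \cite{BS,AHT}. The heat kernel satisfies $p_t(x,y)\le C\mu(B_{\sqrt t}(x))^{-1}e^{-d^2(x,y)/5t}$ \cite{JLZ}. Heat kernels converge under pointed measured Gromov--Hausdorff convergence \cite{AHT}.

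\item[(R3)] If $k=n$, then $\mu=\theta\Hn$ for a constant $\theta$ \cite{Honda}, and $\Hn(X)\le|S^n|$ with equality only for the round sphere \cite{DG,HM}. Tangent cones are metric cones, and $\Hn$ is continuous along blow-ups. The points at which no tangent cone splits off $\R^{l+1}$ form a set of dimension at most $l$ \cite{DG}.

\item[(R4)] Let $k=n$. For each $\varepsilon>0$ there is $\delta>0$ with the following property. If $B_{r/\delta}(p)$ is $\delta r$-Gromov--Hausdorff close to the Euclidean ball, there is a harmonic map $u:B_{10r}(p)\to\R^n$ that can be normalized at every scale. That is, for all $y\in B_r(p)$ and $s\le r$, some composition $\tilde u$ of $u$ with an invertible affine map satisfies $\tilde u(y)=0$, is a $C(n)$-Lipschitz $\varepsilon s$-Gromov--Hausdorff approximation from $B_{4s}(y)$ to the Euclidean ball, and obeys
\[
\fint_{B_{4s}(y)}\big|\langle\nabla\tilde u^a,\nabla\tilde u^b\rangle-\delta^{ab}\big|+s^2|\Hess\tilde u|^2\le\varepsilon .
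\]
This is the transformation theorem, see \cite{CJN}, \cite[Section 3]{BNS} and \cite{HP}.
\end{itemize}

\subsection{Comparison between the spinor and the scalar heat kernel}

Fix $y\in M$ and a unit spinor $\sigma$ at $y$. Define $v=p_t(\cdot,y)$, $\phi=H_t(\cdot,y)\sigma$ and $a=\phi/v$, so that $|a|\le1$. Put
\[
\mathfrak e(t)=\int v\big(|\hn a|^2+V|a|^2\big),\qquad \mathfrak d(t)=1-\int v|a|^2\ge0 .
\]

\begin{lemma}\label{lem:LY}
We have $\mathfrak d'=2\mathfrak e$, and
\begin{gather}
\int\frac{|\hD\phi|^2}{v}\le\frac n{2t},\label{LY}\\
\int|a|^2\frac{|\nabla v|^2}v\le\frac nt+2n\,\mathfrak e(t),\qquad Q(\sqrt v\,a)\le\frac n{2t}+(n+2)\,\mathfrak e(t).\label{LY2}
\end{gather}
Moreover, $\hD H_t$ has norm at most $\sqrt{n/2t}$ on $L^\infty$.
\end{lemma}

\begin{proof}
If $vb$ solves $\partial_t(vb)=-L(vb)$, then
\begin{equation}\label{quot}
(\partial_t-\Delta)(v|b|^2)=-2v\big(|\hn b|^2+V|b|^2\big).
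\end{equation}
Taking $b=a$ gives $\mathfrak d'=2\mathfrak e$. Since $\hD$ commutes with $L$, we may also take $b=\hD\phi/v$. Then $I=\int v|b|^2$ satisfies
\[
I^2=\Big(\int\langle\phi,\hD b\rangle\Big)^2\le n\int v|\hn b|^2\le-\tfrac n2I',
\]
which implies \eqref{LY}. The inequalities \eqref{LY2} follow from $\hD\phi=\nabla v\cdot a+v\hD a$. Finally, \eqref{LY} gives $\int|\hD\phi|\le\sqrt{n/2t}$. This bounds $\hD H_t$ on $L^1$, and by duality on $L^\infty$.
\end{proof}

\begin{lemma}\label{lem:conc}
For $\ell>0$, $\Lambda\ge1$ and $0<t<T$,
\[
\int_{\{v_t>\ell e^{2\Lambda}\}}v_t\le\int_{\{v_T>\ell e^{\Lambda}\}}v_T+\frac{C(n)}\Lambda\log\frac Tt+C(n)\,\mathfrak d(T).
\]
\end{lemma}

\begin{proof}
Let $\Theta:\R\to[0,1]$ vanish below $\Lambda$, equal $1$ above $2\Lambda$, and satisfy $|\Theta'|+|\Theta''|\le C/\Lambda$. By \eqref{quot}, integration by parts and \eqref{LY2},
\[
\Big|\frac d{dt}\int v|a|^2\,\Theta\big(\log\tfrac v\ell\big)\Big|\le2\mathfrak e+\frac C\Lambda\int\Big(|a|^2\frac{|\nabla v|^2}v+|a||\hn a||\nabla v|\Big)\le C\mathfrak e+\frac C{\Lambda t}.
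\]
Now integrate from $t$ to $T$.
\end{proof}

Given a spinor field $\psi$, we choose $\sigma$ with $\psi(y)=|\psi(y)|\sigma$, and indicate the pole by a superscript.

\begin{lemma}\label{lem:dom}
For all $t>0$,
\[
\iint p_t(x,y)\big||\psi(y)|a_t^y(x)-\psi(x)\big|^2\,dx\,dy+\int|\psi(y)|^2\,\mathfrak d^y(t)\,dy\le2tQ(\psi).
\]
\end{lemma}

\begin{proof}
The left side equals $2\int\langle\psi-H_t\psi,\psi\rangle$.
\end{proof}

\subsection{Singular limits}

\begin{proposition}\label{example}
Let $N^{n-1}$ be a closed spin manifold with a Killing spinor. Then $S^1\times N$ carries metrics with $R=n(n-1)$ and $\lambda\to n/2$ that converge smoothly, outside a neck of vanishing volume, to the suspension $dt^2+\cos^2t\,g_N$.
\end{proposition}

\begin{proof}
For small $m>0$, let $f>0$ be the non-constant periodic solution of $f'^2=1-f^2-2mf^{2-n}$ with a maximum at $0$. The metric $dt^2+f^2g_N$, closed up after one period, has $R=n(n-1)$. As $m\to0$, the period tends to $\pi$ and $f\to\cos t$ on $(-\pi/2,\pi/2)$. The cone over the suspension is $\R\times C(N)$, so the suspension has a Killing spinor \cite{Baer1}. Cutting it off near the tips, which have zero capacity, gives spinors with $Q\to0$ and $L^2$-norm bounded below. By \eqref{L}, $\lambda\to n/2$.
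\end{proof}

\section{Proof of Theorem \ref{rcd}: construction of the limit}\label{sec:limit}

We often omit the index $i$. The statements in Theorem \ref{rcd} about the dimension are proved in Section \ref{sec:main}.

\subsection{Choosing the regions}

\begin{proposition}\label{regions}
There are smooth open sets $\Omega_i\subset M_i$ and spinors $\psi_i$ supported in $\Omega_i$ with $|\psi_i|\le1$ such that
\begin{equation}\label{good}
|\partial\Omega_i|+Q(\psi_i)+|\Omega_i\cap\{|\psi_i|\ne1\}|=o(|\Omega_i|).
\end{equation}
Moreover, for each $\varepsilon>0$ there are arbitrarily large $T$ with
\begin{equation}\label{mix}
\limsup_{i\to\infty}\fint_{\Omega_i}\big\|p_T(x,\cdot)-|\Omega_i|^{-1}1_{\Omega_i}\big\|_{L^1}\,dx\le\varepsilon .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Psi$ be an eigenspinor for $\lambda(M_i)$ such that $m=|\Psi|^2dV$ is a probability measure. Then $\kappa=Q(\Psi)\to0$. We use Lemma \ref{lem:dom} for $\Psi$.

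\emph{Step 1: the heat kernel forgets its pole.} Fix $T\ge3$, and choose $T'\in[T,T+1]$ with $\int\mathfrak e^y(T')\,dm(y)\le(T+1)\kappa$. Consider the spinors $\Psi^y=\sqrt{p_{T'}(\cdot,y)}\,\Psi$. Integrating their spectral measures for $\hD$ over $y$ gives a probability measure $\varsigma$ on $(-\infty,-n]\cup[0,\infty)$. With $q(\tau)=\tau(\tau+n-1)$, set
\[
f(s)=\int e^{-sq}\,d\varsigma,\qquad h(s)=\int\tau e^{-sq}\,d\varsigma,\qquad A(x,z)=\int\sqrt{p_{T'}(x,y)p_{T'}(z,y)}\,dy\le1 .
\]
By Lemma \ref{lem:dom}, $\Psi^y$ differs from $|\Psi(y)|\sqrt{v^y}\,a^y$, taken at time $T'$, by $o(1)$ in $L^2(M\times M)$. Hence \eqref{LY2} yields
\begin{equation}\label{f1}
f(s)\ge1-\frac{ns}{2T}-o(1).
\end{equation}
Here and below, $o(1)$ refers to $i\to\infty$ with $T$ fixed and $s$ bounded. Next,
\[
h(s)=\iint|\Psi(z)|\,\big\langle\hD\phi^z_s(x),\Psi(x)\big\rangle A(x,z)\,dx\,dz .
\]
By \eqref{LY} and Lemma \ref{lem:dom}, replacing $\Psi(x)$ by $|\Psi(z)|a^z_s(x)$ changes this by at most $\sqrt{n\kappa}$. Clifford multiplication is skew, so $\langle\hD\phi,a\rangle=v\langle\hD a,a\rangle$. Therefore $\int_0^S|h|\,ds\le2S\sqrt{n\kappa}\to0$ for each $S$.

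For $s\ge1$ we have $qe^{-2sq}\le C\tau e^{-sq}$ if $\tau\ge0$, while $q\ge|\tau|\ge n$ if $\tau\le-n$. Thus
\[
-f'(2s)\le Ch(s)+Ce^{-s}\qquad(s\ge1).
\]
We integrate this from $s=\log T$ and use \eqref{f1} at $2\log T$. Since $f$ is non-increasing, we obtain $f(S)\ge1-CT^{-1}\log T-o(1)$ for all bounded $S$.

On the other hand, Kato's inequality and symmetry give $f(S)\le\iint p_S(x,z)A(x,z)\,dx\,dm(z)$. Also $\|p_{T'}(x,\cdot)-p_{T'}(z,\cdot)\|_{L^1}^2\le8(1-A(x,z))$. Consequently,
\begin{equation}\label{forget}
\iint p_S(x,z)\,\|p_{T'}(x,\cdot)-p_{T'}(z,\cdot)\|_{L^1}\,dx\,dm(z)\le CT^{-1/3}+o(1).
\end{equation}

\emph{Step 2: choosing a pole.} Let $T_k$ be the time $T'$ associated with $T=64^k$. Let $K=K(i)\to\infty$ so slowly that $S=T_K$ satisfies $S\kappa\to0$, and the left side of \eqref{forget} is at most $C4^{-k}$ for $T'=T_k$ and all $k\le K$. By Markov's inequality and \eqref{LY2}, there is a point $z$ such that $\nu=p_S(\cdot,z)$ and $\chi=\sqrt\nu\,a^z_S$ satisfy
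\begin{equation}\label{pole}
\int\nu(x)\|p_{T_k}(x,\cdot)-p_{T_k}(z,\cdot)\|_{L^1}\,dx\le C2^{-k}\quad(k\le K),\qquad Q(\chi)+\int(\nu-|\chi|^2)\to0 .
\end{equation}
For $k=K$ this says that $p_S(x,y)/\nu(y)\to1$ in $\nu\otimes\nu$-probability. By symmetry, the same holds for $p_S(x,y)/\nu(x)$. So there are constants $\ell=\ell_i$ with $\nu/\ell\to1$, and hence $|\chi|^2/\ell\to1$, in $\nu$-probability.

\emph{Step 3: cutting.} Since $\int|\nabla|\chi|^2|\to0$, the coarea formula gives a regular value $c\in(\ell/8,\ell/4)$ for which $\Omega=\{|\chi|^2>c\}$ has $|\partial\Omega|=o(1/\ell)$. We have $\nu>\ell/8$ on $\Omega$, so $\|\nu-\ell1_\Omega\|_{L^1}\to0$ and $\ell|\Omega|\to1$. Let $\beta$ be a smooth cutoff that vanishes below $1/4$ and equals $1$ above $1/2$. Then $\psi=\beta(|\chi|^2/\ell)\,\chi/|\chi|$ has $Q(\psi)\le CQ(\chi)/\ell$, and \eqref{good} follows.

Finally, $\iint p_t(x,y)(|\chi(x)|-|\chi(y)|)^2\le2tQ(\chi)$ shows that $\|P_t\nu-\nu\|_{L^1}\to0$ for bounded $t$. By \eqref{pole}, $p_{T_k}(z,\cdot)$ is within $C2^{-k}$ of $P_{T_k}\nu$. Hence $\int\nu(x)\|p_{T_k}(x,\cdot)-\nu\|_{L^1}\,dx\le C2^{-k}+o(1)$. As $P_t$ contracts $L^1$, we obtain \eqref{mix} with $T=64^k+1$ for large $k$.
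\end{proof}

\subsection{From functions to spinors}

For the rest of this section, integrals and norms on $M_i$ refer to $\mu_i$. We write $\approx$ if the difference tends to zero in $L^2(M_i,\mu_i)$. By \eqref{good}, we have $\hn\psi\approx0$ and $|\psi|\approx1_\Omega\approx P_t1_\Omega$.

\begin{lemma}\label{transplant}
Let $|f_i|\le C1_{\Omega_i}$ and $t>0$. Put $u=P_tf$, $\varphi=H_t(f\psi)$ and $\eta=\hD\varphi$. Then
\[
\varphi\approx u\psi,\qquad L\varphi\approx-(\Delta u)\psi,\qquad\eta\approx\nabla u\cdot\psi,\qquad L\eta\approx-\nabla\Delta u\cdot\psi .
\]
The function $h_u=-\langle L\varphi,\psi\rangle$ and the vector field $\xi_u=\sum_j\langle\eta,e_j\cdot\psi\rangle e_j$ are supported in $\Omega$ and bounded in $L^\infty\cap W^{1,2}$. They satisfy $h_u\approx\Delta u$ and $\xi_u\approx\nabla u$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:LY} and the spectral theorem, each $\hD^k\varphi$ is bounded in $L^\infty\cap W^{1,2}$. This gives the bounds on $h_u$ and $\xi_u$. Lemma \ref{lem:dom} gives $w:=\varphi-u\psi\approx0$. Second time derivatives are bounded in $L^2$, so we may differentiate this relation and $u\approx1_\Omega u$ in $t$. This yields the claims about $L\varphi$ and $h_u$.

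Both $\|w\|_\infty$ and $Q(w)$ are bounded, and $Q(\psi)\to0$. Therefore
\begin{align*}
Q(w)&=\int\langle L\varphi,w\rangle-\int\langle\psi,\hn_{\nabla u}w\rangle+o(1)\\
&=\int\langle L\varphi,w\rangle+\int\Delta u\,\langle\psi,w\rangle+\int\langle\hn_{\nabla u}\psi,w\rangle+o(1)\to0 .
\end{align*}
Thus $\hn\varphi\approx du\otimes\psi$. This gives the claim about $\eta$ and, by differentiation in $t$, the one about $L\eta$. It also gives
\[
\int|\nabla u|^2|\psi|^2=Q(\varphi)+o(1)=-\int u\Delta u+o(1)=\int|\nabla u|^2+o(1).
\]
Hence $\xi_u\approx|\psi|^2\nabla u\approx\nabla u$.
\end{proof}

\subsection{The limit Dirichlet form}

From now on, limits are taken along a fixed non-principal ultrafilter. The theorems involve only countably many limits, so they will also hold along a subsequence.

Let $(Z,\mu)$ be the ultraproduct of the probability spaces $(\Omega_i,\mu_i)$, with the Loeb measure. Elements of $L^\infty(Z)$ are represented by uniformly bounded sequences $f_i$ supported in $\Omega_i$, modulo $\approx$. The heat semigroups induce a semigroup $P_t$ of symmetric Markov operators on $L^2(Z)$ with $P_t1=1$. Let
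\[
\cT=\bigcup_{t>0}P_tL^\infty(Z),
\]
and let $\mathbb H$ be its closure in $L^2(Z)$. Then $P_t$ vanishes on $\mathbb H^\perp$ and is strongly continuous on $\mathbb H$. Denote its generator by $\Delta$ and its quadratic form by $\cE$. The space $\cT$ is a core for $\cE$.

We always represent $u=P_tf\in\cT$ by $u_i=P_tf_i$. By Lemma \ref{transplant}, $\Delta u$ lies in $\cT$ and is represented by $h_u$, and $\cE(u)=\lim\int|\xi_u|^2$. For any bounded representatives $w_i\approx1_{\Omega_i}w_i$ of a function $w$, the inequality $\int(w_i-P_tw_i)w_i\le t\int|\nabla w_i|^2$ shows that
\begin{equation}\label{lsc}
\lim\int|\nabla w_i|^2<\infty\quad\Longrightarrow\quad w\in D(\cE)\ \text{ and }\ \cE(w)\le\lim\int|\nabla w_i|^2 .
\end{equation}
In particular, $\mathbb H$ is a closed sublattice containing the constants. So $\mathbb H=L^2(Z,\mathcal F)$ for a $\sigma$-algebra $\mathcal F$, and $\cE$ is a Dirichlet form.

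Bounded sequences of vector fields supported in $\Omega_i$, completed in $L^2$, form a Hilbert module over $L^\infty(Z)$. The map $u\mapsto\xi_u$ extends to a map $\nabla$ from $D(\cE)$ to this module with $\cE(u)=\int|\nabla u|^2$. The function $\Gamma(u,w)=\langle\nabla u,\nabla w\rangle$ is $\mathcal F$-measurable, by \eqref{lsc} applied to $\langle\xi_u,\xi_w\rangle$.

To prove the chain rule, let $u\in\cT^k$, let $F$ be smooth with $F(0)=0$, and put $w_i=F(u_i)-P_sF(u_i)$. Then $w_i$ is uniformly bounded and $\|w_i\|_2\le C\sqrt s$. By the spectral theorem and Lemma \ref{transplant},
\[
\lim\int|\nabla w_i|^2\le\lim\int\langle\nabla F(u_i),\nabla w_i\rangle=-\lim\int w_i\,\Delta F(u_i)\le C\sqrt s .
\]
Letting $s\to0$ gives $\nabla F(u)=\sum_j\partial_jF(u)\nabla u^j$. For $F$ with bounded derivatives this extends to $D(\cE)$ by density. Hence $\cE$ is strongly local with carr\'e du champ $\Gamma$.

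\begin{proposition}\label{BE}
The form $\cE$ satisfies $\mathrm{BE}(n-1,n)$. Moreover, for bounded $f\ge0$,
\begin{equation}\label{fisher}
\Gamma(P_tf)\le\frac n{2t}\|f\|_\infty^2,\qquad\int\frac{\Gamma(P_tf)}{P_tf}\,d\mu\le\frac n{2t}\int f\,d\mu .
\end{equation}
\end{proposition}

\begin{proof}
We use the notation of Lemma \ref{transplant}, with $h=h_u$ and $\xi=\xi_u$. The first bound in \eqref{fisher} is the $L^\infty$ bound on $\eta$. The second follows from \eqref{LY} and
\[
|\eta(x)|^2\le u(x)\int f(y)\frac{|\hD\phi^y_t(x)|^2}{p_t(x,y)}\,dV(y).
\]

Now let $u\in\cT$ be arbitrary, and let $\zeta=P_s\zeta_0$ with $\zeta_0\ge0$ bounded. We test $\hn_j\eta$ against
\[
\tau_j=\tfrac hn\,e_j\cdot\psi+\big(e_j\cdot\xi+\langle e_j,\xi\rangle\big)\cdot\psi .
\]
Put $B=h^2/n+(n-1)|\xi|^2$. Then $\sum_j|\tau_j|^2=B|\psi|^2$ and
\[
\sum_j\langle\hn_j\eta,\tau_j\rangle=-\big\langle\hD\eta,\tfrac hn\psi+\xi\cdot\psi\big\rangle+\langle\hn_\xi\eta,\psi\rangle .
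\]
By \eqref{L}, $\hD\eta=L\varphi-(n-1)\eta\approx-h\psi-(n-1)\xi\cdot\psi$. So the first term on the right is $\approx B$. Since $\langle\eta,\psi\rangle\approx0$, the second term satisfies
\[
\int\zeta\langle\hn_\xi\eta,\psi\rangle=-\int\Div(\zeta\xi)\langle\eta,\psi\rangle+o(1)\to0 .
\]
From $|\hn_j\eta|^2\ge2\langle\hn_j\eta,\tau_j\rangle-|\tau_j|^2$ we obtain $\lim\int\zeta|\hn\eta|^2\ge\lim\int\zeta B$. Inserting this into $\frac12\Delta|\eta|^2+\langle L\eta,\eta\rangle\ge|\hn\eta|^2$ gives
\[
\int\tfrac12\Gamma(u)\Delta\zeta-\zeta\,\Gamma(u,\Delta u)\,d\mu\ge\int\zeta\Big(\frac{(\Delta u)^2}n+(n-1)\Gamma(u)\Big)d\mu .
\]
For $u=P_{t-s}f$ this is the condition $\mathrm{BE}(n-1,n)$ of \cite[Corollary 2.3]{AGS}. It holds for bounded $f$, and thus for all $f\in\mathbb H$ by approximation.
\end{proof}

\subsection{The limit space}

Let $\mathcal L$ be the set of bounded $w\in D(\cE)$ with $\Gamma(w)\le1$. For $w\in\mathcal L$ and $f\ge0$, \eqref{fisher} gives $|\cE(w,P_sf)|\le\sqrt{n/2s}\,\|f\|_1$. Integrating in $s$, we get
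\begin{equation}\label{unif}
\|P_tw-w\|_\infty\le\sqrt{2nt}\qquad(w\in\mathcal L).
\end{equation}
By $\mathrm{BE}(n-1,n)$, we have $e^{(n-1)t}P_tw\in\mathcal L$. By \eqref{mix}, the only invariant functions are constants, so $P_tw\to\int w$ in $L^2$. Summing \eqref{unif} over unit time steps gives $\|w-\int w\|_\infty\le C(n)$.

Combined with the first bound in \eqref{fisher}, this shows that $\|P_Tf-\int f\|_\infty\le Ce^{-T}\|f\|_\infty$. By duality, $\|P_Tf-1\|_1\le Ce^{-T}$ for every probability density $f$.

Let $\Lambda>1$. Let $\Theta$ be the convex $C^1$ function that vanishes on $[0,\Lambda]$ and has $\Theta''(s)=(s\log\Lambda)^{-1}1_{[\Lambda,\Lambda^2]}(s)$. Differentiating $\int\Theta(P_sf)$ and using \eqref{fisher}, we find for all probability densities $f$ that
\[
\int(P_tf-\Lambda^2)_+\le\int\Theta(P_tf)\le Ce^{-T}+\frac{n\log(T/t)}{2\log\Lambda}.
\]
So $P_t$ is weakly compact on $L^1$. By the Dunford--Pettis theorem, $P_{2t}$ is compact on $L^1$, and hence on $L^\infty$. By \eqref{unif}, $\mathcal L$ is totally bounded in $L^\infty$ modulo constants.

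The uniform closure of the algebra $\R\mathcal L$ is therefore isomorphic to $C(X)$ for a compact metrizable space $X$. It contains $\cT$ as a dense subspace. The measure $\mu$ becomes a measure of full support on $X$, and $L^2(X,\mu)=\mathbb H$. The distance $d$ of (R1) is continuous by total boundedness and separates points, so it induces the topology. By (R1), $(X,d,\mu)$ is an $\mathrm{RCD}(n-1,n)$ space.

Finally, choose a sequence $u^j\in\cT$ that is dense in $C(X)$. It embeds $X$ into a product of compact intervals, and the representatives $u^j_i$ map $\Omega_i$ into the same product. By the Stone--Weierstrass theorem, $G(u^1_i,u^2_i,\dots)$ represents $G|_X$ for every continuous $G$. This applies in particular to the distance from $X$. Let $F_i(x)$ be a Borel choice of a point of $X$ nearest to $(u_i^j(x))_j$. Then $w\circ F_i$ represents $w$ for every $w\in C(X)$. This is the convergence asserted in Theorem \ref{rcd}.

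\section{Proofs of Theorem \ref{main} and Theorem \ref{bishop}}\label{sec:main}

Let $\mathsf v=\lim|\Omega_i|\in[0,\infty]$, and let $\omega_n$ be the volume of the Euclidean unit ball.

\subsection{No volume is hidden}

\begin{proposition}\label{upper}
If $\mathsf v>0$, then $X$ has essential dimension $n$ and $\mathsf v\le\Hn(X)$.
\end{proposition}

\begin{proof}
In this proof, integrals over $M_i$ refer to $dV$.

\emph{Step 1: an inequality on $M_i$.} Let $c=n(n-2)/4$, and let $x$ be a point with $|\psi(x)|=1$. Define $G$, $b$ and $\gamma$ by
\[
(c-\Delta)G=\delta_x,\qquad G=\frac{b^{2-n}}{n(n-2)\omega_n},\qquad D\gamma=\delta_x\,\psi(x).
\]
Away from $x$, the refined Kato inequality $|\nabla\gamma|^2\ge\frac n{n-1}|\nabla|\gamma||^2$ holds \cite{CGH}. So $w=(n\omega_n|\gamma|)^{(n-2)/(n-1)}$ satisfies $\Delta w\ge cw$ wherever it is positive. Moreover, $w/b^{2-n}\to1$ at $x$. The maximum principle gives
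\[
n\omega_n|\gamma|\le b^{1-n}.
\]
The flux of $\nabla G$ through each regular level set is at most $1$. Hence $\int_{\{b<r\}}|\nabla b|^2\le\omega_nr^n$ by the coarea formula. For $\zeta=(1-b^n/r^n)_+$ we have $|\gamma||\nabla\zeta|\le|\nabla b|/(\omega_nr^n)$. Therefore
\begin{equation}\label{green}
1=\int\langle\gamma,D(\zeta\psi)\rangle\le\left(\frac{|\{b<r\}|}{\omega_nr^n}\right)^{1/2}+\frac n2\int_{\{b<r\}}|\gamma|+\int|\gamma||\hD\psi| .
\end{equation}
By \eqref{L}, $\gamma=\int_0^\infty e^{-ct}(\hD+\frac n2-1)\phi^x_t\,dt$. So \eqref{LY} gives, for any function $f\ge0$,
\begin{equation}\label{green2}
\int|\gamma|f\le C\int_0^\infty e^{-ct}(1+t^{-1/2})\big(P_t(f^2)(x)\big)^{1/2}\,dt .
\end{equation}

\emph{Step 2: a generic pole.} For almost every point $(x_i)\in Z$, with $p=\lim F_i(x_i)$, the following hold for all $j$ and all rational $t>0$:
\begin{itemize}
\item $|\psi(x_i)|=1$, $\mathfrak d^{x_i}(t)\to0$ and $P_t1_\Omega(x_i)\to1$;
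\item the right side of \eqref{green2} tends to zero for $f=|\hD\psi|$;
\item $\liminf_{T\to\infty}\lim_i\|p_T(x_i,\cdot)-|\Omega|^{-1}1_\Omega\|_{L^1}=0$;
\item $P_tu^j_i(x_i)\to P_tu^j(p)$, and $p$ is a generic point as in (R2), unless $X$ is a point.
\end{itemize}
Indeed, the quantities that should vanish tend to zero on average, by \eqref{good}, \eqref{mix} and Lemma \ref{lem:dom}, and $p$ is distributed according to $\mu$.

By Lemma \ref{lem:conc} with $\ell=1/|\Omega|$, the $\mu_i$-densities $|\Omega|p_t(x_i,\cdot)$ are uniformly integrable along the ultrafilter. So they represent functions $q_t\in L^1(Z)$ with $q_{t+s}=P_sq_t$. These are $\mathcal F$-measurable and satisfy $\int q_tu^j=P_tu^j(p)$. Thus $q_t$ is the heat kernel of $X$ with pole $p$. Consequently $|\Omega|G$ is uniformly integrable and represents $G_X=\int_0^\infty e^{-ct}q_t\,dt$.

We have $\mu_i(\{b<r\})\le Cr^{n-2}/|\Omega|$. Since $\mathsf v>0$, uniform integrability and \eqref{green2} show that the last two terms of \eqref{green} vanish as $i\to\infty$ and then $r\to0$. Hence
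\begin{equation}\label{level}
\liminf_{r\to0}\,\lim_i\frac{|\{b<r\}|}{\omega_nr^n}\ge1 .
\end{equation}
If $\mathsf v=\infty$, then $|\{b<r\}|\le Cr^{n-2}\int_{\{b<r\}}G\to0$ for each $r$, again by uniform integrability. So $\mathsf v<\infty$, and \eqref{level} becomes
\begin{equation}\label{level2}
\mathsf v\,\mu\Big(\Big\{G_X>\frac{\mathsf v\,r^{2-n}}{n(n-2)\omega_n}\Big\}\Big)\ge(1-o(1))\,\omega_nr^n\qquad(r\to0).
\end{equation}

\emph{Step 3: the singularity of $G_X$.} By \eqref{level2}, $G_X$ is unbounded, so $X$ is not a point. Let $k$ be its essential dimension and $k'=\max\{k,9/4\}$. By (R2), $G_X\le Cd(p,\cdot)^{2-k'}$, and so $\mu(\{G_X>\Lambda\})\le C\Lambda^{-k/(k'-2)}$. If $k<n$, this exponent exceeds $n/(n-2)$, which contradicts \eqref{level2}.

Thus $k=n$, and $\mu=\theta\Hn$ with $\theta=1/\Hn(X)$. Blowing up at $p$ and using (R2) with dominated convergence, we get
\[
G_X=(1+o(1))\frac{d(p,\cdot)^{2-n}}{\theta\,n(n-2)\omega_n}\qquad\text{near }p .
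\]
The left side of \eqref{level2} is therefore asymptotic to $(\theta\mathsf v)^{-2/(n-2)}\omega_nr^n$. Hence $\theta\mathsf v\le1$.
\end{proof}

In the next three subsections we assume only that $X$ has essential dimension $n$.

\subsection{The spinor in the limit}

We encode a spinor $\sigma$ by the collection $\Phi(\sigma)$ of its bilinear forms, see Appendix \ref{app}. Expressions such as $\Phi(Y_1,\dots,Y_p)$ refer to any one member of degree $p$. Recall from there that
\begin{equation}\label{divPhi}
\Div\Phi(\psi)=\mathsf C\Phi(\psi)+O(|\hn\psi|)
\end{equation}
for a fixed linear map $\mathsf C$.

Let $\mathsf G$ be the compact group generated by $\operatorname{Spin}(n)$ and the operators $\exp(Y\cdot)$. It is an image of $\operatorname{Spin}(n+1)$. For a $\mathsf G$-invariant Lipschitz function $\beta$ with $\beta(0)=0$, we have $|\nabla\beta(\psi)|\le C|\hn\psi|$. By \eqref{lsc}, $\beta(\psi)$ represents a constant. So $\psi$ converges in measure on $\Omega$ to a single orbit $\mathsf G\sigma_0$ of unit spinors. The set $\cK=\Phi(\mathsf G\sigma_0)$ is a compact $SO(n)$-invariant manifold.

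\begin{proposition}\label{forms}
There are a measurable orientation of $X$ and measurable forms $\Phi$ on $X$, with values in $\cK$ in oriented orthonormal frames, such that:
\begin{enumerate}
\item[(a)] For Lipschitz functions $u_0,\dots,u_p$,
\[
\int\Phi(\nabla u_0,\dots,\nabla u_p)\,d\mu=-\int u_0\,(\mathsf C\Phi)(\nabla u_1,\dots,\nabla u_p)\,d\mu .
\]
For the volume form, the right side is zero.
\item[(b)] If $u_1,\dots,u_p\in D(\Delta)$ are Lipschitz, then $\Phi(\nabla u_1,\dots,\nabla u_p)\in W^{1,2}$. Its gradient is bounded by $C(\Lambda)(1+\sum_k|\Hess u_k|)$ on the set where all $|\nabla u_k|\le\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat functions in $\cT$, since the general case follows by approximating $u$ by $P_tu$. The functions $\Phi(\psi)(\xi_{u_1},\dots,\xi_{u_p})$ are bounded in $L^\infty\cap W^{1,2}(\mu_i)$. By \eqref{lsc}, they represent elements of $W^{1,2}(X)$.

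Up to a null set, $X$ is covered by countably many sets $\{\det\Gamma(z_a,z_b)>0\}$ with $z_1,\dots,z_n\in\cT$. On each of them we apply the Gram--Schmidt process to both $\xi_{z_a}$ and $\nabla z_a$. This shows that the limit functions arise by evaluating forms $\Phi$ on $\nabla u_1,\dots,\nabla u_p$. These forms take values in $\cK$ for the orientation given by the limit of the volume forms.

Since $\xi_u\approx\nabla u$, for every sequence of $2$-forms $\Xi$ bounded in $W^{1,2}(\mu_i)$ we have
\begin{equation}\label{closed}
\int\langle d\xi_u^\flat,\Xi\rangle\,d\mu_i=\int\langle\xi_u^\flat-du,d^*\Xi\rangle\,d\mu_i\to0 .
\end{equation}
To prove (a), replace $\xi_{u_0}$ by $\nabla u_0$ in $\int\Phi(\psi)(\xi_{u_0},\dots,\xi_{u_p})\,d\mu_i$ and integrate by parts. By antisymmetry, derivatives of $\xi_{u_k}$ enter only through $d\xi_{u_k}^\flat$. These terms vanish in the limit by \eqref{closed}, and \eqref{divPhi} gives (a).

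For (b), consider sequences $f_i$ bounded in $L^2(\Omega_i,\mu_i)$. Write $f_i\rightharpoonup f\in L^2(X)$ if $\int f_i\zeta_i\,d\mu_i\to\int f\zeta\,d\mu$ for all $\zeta\in\cT$. This convergence is compatible with multiplication by bounded representatives of elements of $L^\infty(X)$. If $f_i$ is supported in $\Omega_i$, is bounded in $L^\infty\cap W^{1,2}$ and represents $f$, then $\xi_w(f_i)\rightharpoonup\Gamma(w,f)$. To see this, replace $\xi_w$ by $\nabla w$ and integrate by parts.

By \eqref{closed}, $d\xi_u^\flat(\xi_w,\xi_z)\rightharpoonup0$. Modulo terms of this kind,
\[
2\langle\nabla_{\xi_w}\xi_u,\xi_z\rangle=\xi_w\langle\xi_u,\xi_z\rangle+\xi_z\langle\xi_u,\xi_w\rangle-\xi_u\langle\xi_w,\xi_z\rangle .
\]
Hence $\langle\nabla_{\xi_w}\xi_u,\xi_z\rangle\rightharpoonup\Hess u(\nabla w,\nabla z)$. Now differentiate $\Phi(\psi)(\xi_{u_1},\dots,\xi_{u_p})$ along $\xi_w$, multiply by $\det\langle\xi_{z_a},\xi_{z_b}\rangle$, and expand $\nabla_{\xi_w}\xi_{u_k}$ in the $\xi_{z_a}$ by Cramer's rule. Since $|\nabla\Phi(\psi)|\le C(1+|\hn\psi|)$, we obtain in the limit
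\[
\big|\Gamma\big(w,\Phi(\nabla u_1,\dots,\nabla u_p)\big)\big|\le C(\Lambda)\Big(1+\sum_k|\Hess u_k|\Big)|\nabla w| .
\]
This holds for all $w\in\cT$, hence for all $w\in W^{1,2}$, and (b) follows.
\end{proof}

\subsection{Regularity}

\begin{proposition}\label{epsreg}
There is $\delta>0$ with the following property. If $r\le\delta$ and $B_{r/\delta}(p)$ is $\delta r$-close to the Euclidean ball, then $B_{r/100}(p)$ is a smooth Riemannian manifold on which, locally, $\Phi=\Phi(\sigma)$ for a Killing spinor $\sigma$. All derivatives of $g$ and $\Phi$ obey scale-invariant bounds in harmonic coordinates.
\end{proposition}

\begin{proof}
We apply (R4) with a small $\varepsilon$. Constants may depend on $n$ and $\cK$, and $\varepsilon'$ denotes quantities that tend to zero with $\varepsilon$ and $\delta$. By (R4), $u$ is injective on the closure of $U=B_{r/2}(p)$.

\emph{Step 1: a first order system.} Put $g^{ab}=\Gamma(u^a,u^b)$ and $\Phi^{a_1\dots a_p}=\Phi(\nabla u^{a_1},\dots,\nabla u^{a_p})$. Let $j$ be the volume form evaluated on $\nabla u^1,\dots,\nabla u^n$, so that $j^2=\det g^{ab}$.

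Consider any ball as in (R4), with its normalized chart. By Proposition \ref{forms}(b) and the Poincar\'e inequality, all these functions are $\varepsilon'$-close in mean to constants, and $g^{ab}$ is close to $\delta^{ab}$. In particular, $j$ has one sign on most of each ball. Comparing nearby balls and using Lebesgue's differentiation theorem, we see that $j$ has one sign almost everywhere. After reflections, $j>0$ for $u$ and for all normalized charts.

Thus $\sS=(g^{ab}/j,\ \Phi^{a_1\dots a_p}/j)$ takes values in the manifold
\begin{equation}\label{O}
\cO=\Big\{\frac1{\det E}\big(EE^T,\,E\cdot\Phi_0\big):E\in GL^+(n),\ \Phi_0\in\cK\Big\}\cong GL^+(n)\times_{SO(n)}\cK ,
\end{equation}
where $E$ acts on $\Phi_0$ as on multivectors. Note that the first entry determines $EE^T$, because $n\ge3$.

Now take $u_0=\zeta\circ u$ in Proposition \ref{forms}(a), with $\zeta\in C_c^\infty(\R^n\setminus u(\partial U))$. The volume form shows that $u_*(j\mu|_U)$ is a positive constant multiple of Lebesgue measure on the component of $\R^n\setminus u(\partial U)$ containing $u(U)$. So $u$ is a homeomorphism onto this component. The other forms and the harmonicity of $u$ then give
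\begin{equation}\label{system}
\Div\sS=\mathsf F(\sS).
\end{equation}
Here $\Div$ is the Euclidean divergence in the first index, and $\mathsf F(\sS)=(0,\mathsf C\Phi/j)$ is a smooth function on $\cO$. The same system holds in every normalized chart. It is elliptic by Lemma \ref{elliptic}.

\emph{Step 2: small oscillation.} Let $\varrho$ be the distance of a $GL^+(n)$-invariant Riemannian metric on $\cO$. For $x\in B_{r/4}(p)$ and $s\le r/100$, define
\[
\osc B=\min_{\sS_0\in\cO}\fint_B\varrho(\sS,\sS_0)\,d\mu,\qquad\beta(x,s)=\sup\{\osc B_{s'}(y):d(x,y)+s'\le s\}.
\]
These quantities do not depend on the normalization of the chart. By Step 1, on each ball $\sS$ is $\varepsilon'$-close to a constant outside a fraction $\varepsilon'$ of the ball. We apply the John--Str\"omberg and John--Nirenberg inequalities for doubling measures \cite[Chapter III]{ST} to the real functions $\varrho(\sS,\sS_0)$.

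The first inequality gives $\beta=\beta(x,s)\le C\varepsilon'$. For the second, let $B=B_{s'}(y)$ with $d(x,y)+20s'\le s$, let $\sS_0$ realize $\osc B$, and put $\varrho_0=\varrho(\sS,\sS_0)$. Then
\begin{equation}\label{JN}
\mu(B\cap\{\varrho_0>\tau\})\le Ce^{-\tau/C\beta}\mu(B)\qquad(\tau>0).
\end{equation}

\emph{Step 3: decay.} We use the normalized chart of $B$ and rescale the independent variable by $1/s'$. The image of $B$ then contains the Euclidean ball of radius $1/2$. On this image, Lebesgue measure is comparable to $j\mu/\mu(B)$, and $j\le C$. The point $\sS_0$ lies in a fixed compact subset of $\cO$.

Write $\sS-\sS_0=W+N$, where $W$ is the orthogonal projection to $T_{\sS_0}\cO$. By \eqref{O},
\[
|W|\le C(e^{C\varrho_0}-1),\qquad|N|\le C(e^{C\varrho_0}-1)^2,\qquad|\mathsf F(\sS)|\le Ce^{C\varrho_0}.
\]
So \eqref{JN} gives $\|W\|_2\le C\beta$, $\|N\|_2\le C\beta^2$ and $\|\mathsf F\|_2\le C$. Equation \eqref{system} reads $\Div W=-\Div N+s'\mathsf F$, and the operator on the left has constant coefficients and injective symbol. Applying a parametrix to a cutoff of $W$, we can write $W=W_1+W_2$ on the ball of radius $1/4$, with
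\[
\|W_1\|_{C^1}\le C\beta,\qquad\|W_2\|_2\le C(\beta^2+s).
\]

Choose $\sS_1\in\cO$ within $C\beta^2$ of $\sS_0+W_1(0)$. Let $\varepsilon<\vartheta<1/8$, so that the image of $B_{\vartheta s'}(y)$ lies in the ball of radius $2\vartheta$. Where $\varrho_0\le1$, we have $j\ge1/C$ and $\varrho(\sS,\sS_1)\le C(\vartheta\beta+\beta^2+|W_2|+|N|)$. Elsewhere, $\varrho(\sS,\sS_1)\le C\varrho_0^2$. Hence
\[
\osc B_{\vartheta s'}(y)\le C\vartheta\beta+C\vartheta^{-n}(\beta^2+s).
\]
Choosing first $\vartheta$ and then $\varepsilon$ and $\delta$ small, we obtain $\beta(x,\vartheta s/40)\le\frac12\beta(x,s)+Cs$. By iteration and Campanato's criterion, $\sS$ is H\"older continuous.

\emph{Step 4: smoothness.} Since $g^{ab}$ is continuous and positive, the linear maps that normalize $u$ stay bounded. By (R4), $u$ is locally bi-Lipschitz. So $\sS$ is a H\"older continuous solution of the elliptic system \eqref{system}. Difference quotients, $L^q$ estimates and Schauder estimates show that it is smooth, with uniform bounds.

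By the chain rule and mollification, $\Gamma(f)=g^{ab}\partial_af\,\partial_bf$ for Lipschitz $f$. Hence $d$ is locally the distance of $g$. Locally $\Phi=\Phi(\sigma)$ for a smooth unit spinor $\sigma$, and \eqref{system} says that $\Div\Phi(\sigma)=\mathsf C\Phi(\sigma)$. By \eqref{A1} and Lemma \ref{algebra}, $\hn\sigma=0$.
\end{proof}

Consequently, the set $\reg$ of points with a Euclidean tangent cone is open and smooth. The local Killing spinors are determined by $\Phi$ up to sign. Each transition function of the oriented frame bundle therefore has exactly one lift that matches them, and these lifts form a cocycle. So $\reg$ is spin with a global Killing spinor. It follows that $\operatorname{Ric}_g=(n-1)g$ \cite{Friedrich}.

\begin{proposition}\label{codim}
Every tangent cone of $X$ that splits off $\R^{n-3}$ is Euclidean.
\end{proposition}

\begin{proof}
Let $Y$ be an iterated tangent cone. It is a pointed limit of rescalings of $X$, and by Proposition \ref{epsreg} the convergence is smooth on its regular set. So this set is oriented and Ricci-flat, and carries parallel forms $\Phi$ with values in $\cK$.

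First, $Y$ is not a half-space. Otherwise choose compactly supported smooth functions on the closed half-space with $\int dw_1\wedge\dots\wedge dw_n\ne0$. We transplant them from a large compact subset of the interior to the rescalings of $X$, and extend them with uniformly bounded Lipschitz constants and supports. By (R3), the extensions contribute arbitrarily little to the integral. This contradicts Proposition \ref{forms}(a) for the volume form.

Next, let $Y=\R^{n-2}\times C(N)$. By the previous case, $N$ is not an interval. So it is a circle of some length $\alpha\le2\pi$. The holonomy around it preserves $\Phi(\sigma)$, and hence $(\cos\frac\alpha2+\sin\frac\alpha2\,e_1e_2)\cdot\sigma=\pm\sigma$. Since $e_1e_2\cdot\sigma$ is a unit spinor orthogonal to $\sigma$, we get $\alpha=2\pi$.

Finally, let $Y=\R^{n-3}\times C(N)$. All points off the axis are regular by the previous case. So $N$ is a closed oriented surface of curvature one, and $Y=\R^n$.
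\end{proof}

By (R3), $X\setminus\reg$ has dimension at most $n-4$, and it is empty for $n=3$.

\subsection{No volume is missing}

\begin{proposition}\label{lower}
We have $\mathsf v=\Hn(X)$, and conclusion \textup{(2)} of Theorem \ref{main} holds.
\end{proposition}

\begin{proof}
Recall that $\mu=\theta\Hn$, and that $\theta\mathsf v\le1$ by Proposition \ref{upper}. Let $U\Subset U'\Subset\reg$ be smooth coordinate domains. Choose $w\in C_c^\infty(\reg,\R^n)$ restricting to a chart on $U'$, and $\chi\in C_c^\infty(U')$ equal to $1$ on $U$. Extend the coefficients $g^{ab}$ from $w(\operatorname{supp}\chi)$ to a smooth, uniformly positive matrix on $\R^n$.

We represent $w$ by $w_i=(1-\Delta)^{-1}f_i$, where the $f_i$ are smooth bounded representatives of $(1-\Delta)w$ supported in $\Omega_i$. We do the same for $\chi$. Then $\Delta w_i$ is bounded in $L^2(\mu_i)$, so $\|\nabla(w_i-P_tw_i)\|_2^2\le Ct$. Hence $\nabla w_i$ represents $\nabla w$, and
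\begin{equation}\label{gram}
\chi_i^2\big(\langle\nabla w_i^a,\nabla w_i^b\rangle-g^{ab}(w_i)\big)\to0\qquad\text{in }L^1(\mu_i).
\end{equation}
For $\zeta\in C_c^\infty(\R^n)$, integration by parts gives $|\int\chi_i^2\langle\nabla w_i^a,\nabla(\zeta\circ w_i)\rangle\,d\mu_i|\le C\|\zeta\|_\infty$. By \eqref{gram}, the measures $\nu_i=(w_i)_*(\chi_i^2\mu_i)$ therefore satisfy
\[
\nabla\nu_i=\Div E_i+B_i,
\]
where the measures $E_i$ tend to zero and the $B_i$ stay bounded in total variation.

By Allard's strong constancy lemma \cite{Allard}, $\nu_i$ converges \emph{in total variation} to its weak limit $\theta\chi^2dV_g$. We recall the reason. After an arbitrarily fine mollification, $\nu_i$ is the sum of a singular integral of $E_i$ and a potential of $B_i$. The first tends to zero in measure and in distributions, and the second is precompact in $L^1_{\mathrm{loc}}$. Since $\nu_i\ge0$, convergence in $L^1$ follows.

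Let $\delta_i\to0$ slowly, and put $\widetilde F_i=(w|_U)^{-1}\circ w_i$. Let $A_i$ be the set of points of $\Omega_i\cap w_i^{-1}(w(U))$ at which
\[
|\chi_i-1|+|g_i-\widetilde F_i^*g|_{g_i}+d(F_i,\widetilde F_i)<\delta_i .
\]
By \eqref{gram}, the rest of $w_i^{-1}(w(U))$ has vanishing $\chi_i^2\mu_i$-measure. So $(\widetilde F_i)_*(\mu_i|_{A_i})\to\theta\,dV_g|_U$ in total variation. By the area formula, the number $N_i(y)$ of preimages of $y$ in $A_i$ satisfies
\[
\frac{N_i}{\theta|\Omega_i|}\to1\qquad\text{in }L^1(U).
\]
Since $N_i$ is an integer and $\theta\mathsf v\le1$, this forces $\theta\mathsf v=1$ and $N_i\to1$ in $L^1(U)$.

Thus $\widetilde F_i$ is injective on a compact subset of $A_i$ of volume $\Hn(U)-o(1)$. It is an almost isometric embedding on a neighborhood of this subset. Finitely many domains $U$ with disjoint closures cover $X$ up to arbitrarily small measure, and the corresponding sets $A_i$ are eventually disjoint. A diagonal argument now produces $\mathcal G_i$. Replacing $F_i$ by $\widetilde F_i$ on $\mathcal G_i$ changes it by $o(1)$ in measure, so the convergence in Theorem \ref{rcd} persists.
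\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rcd}]
Section \ref{sec:limit} provides $\Omega_i$, $X$ and $F_i$. If $\mathsf v>0$, then $X$ has essential dimension $n$ by Proposition \ref{upper}. Conversely, if $X$ has essential dimension $n$, then $\mathsf v=\Hn(X)>0$ by Proposition \ref{lower}. In this case Propositions \ref{epsreg}, \ref{codim} and \ref{lower} give (1) and (2). By (R3), $\mathsf v\le|S^n|$, with equality only if $X$ is the round sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bishop}]
The Poincar\'e inequality for $|\psi_i|$ and \eqref{good} give
\[
|\Omega_i|\Big(1-\frac{|\Omega_i|}{|M_i|}\Big)\le C\int|\hn\psi_i|^2\,dV+o(|\Omega_i|)=o(|\Omega_i|).
\]
So $|\Omega_i|/|M_i|\to1$. The remaining claims follow by applying Theorem \ref{main} to subsequences.
\end{proof}

\appendix

\section{The bilinear forms of a spinor}\label{app}

We regard the complex spinor module $\Sigma$ as a real vector space. For $0\le p\le n$ and a real-linear $\operatorname{Spin}(n)$-equivariant map $J:\Sigma\to\Sigma$, define
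\[
\Phi_{p,J}(\sigma)(Y_1,\dots,Y_p)=\langle(Y_1\wedge\dots\wedge Y_p)\cdot\sigma,J\sigma\rangle .
\]
Let $\Phi(\sigma)$ be the collection of these forms, with $J$ running through a basis that contains the Clifford volume element. It includes $|\sigma|^2$ times the volume form, and its span is closed under the Hodge star.

The equivariant maps include multiplication by $i$ and an antilinear isomorphism. Hence the operators $J^*\omega$, with $\omega$ in the Clifford algebra, span $\operatorname{End}_\R(\Sigma)$. So $\Phi(\sigma)$ is the image of $\sigma\otimes\sigma$ under an injective linear map.

Write $\Div=\sum_j\iota_{e_j}\nabla_j$. Substituting $\nabla_j\sigma=\hn_j\sigma-\frac12e_j\cdot\sigma$, we obtain for every spinor field
\begin{equation}\label{A1}
\Div\Phi(\sigma)=\mathsf C\Phi(\sigma)+\sum_j\iota_{e_j}\,d\Phi_\sigma(\hn_j\sigma).
\end{equation}
Here $d\Phi_\sigma$ is the differential of the quadratic map $\Phi$, and $\mathsf C$ is an $SO(n)$-equivariant linear map. Its component corresponding to the volume form vanishes.

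\begin{lemma}\label{algebra}
Let $\sigma\ne0$, and let $\tau_1,\dots,\tau_n$ be orthogonal to $\sigma$. If $\sum_j\iota_{e_j}d\Phi_\sigma(\tau_j)=0$, then all $\tau_j$ vanish.
\end{lemma}

\begin{proof}
By Hodge duality, also $\sum_je_j^\flat\wedge d\Phi_\sigma(\tau_j)=0$. Since $\omega e_j=\omega\wedge e_j\pm\iota_{e_j}\omega$, we find
\[
\sum_j\langle\omega e_j\cdot\tau_j,J\sigma\rangle+\langle\omega e_j\cdot\sigma,J\tau_j\rangle=0
\]
for all $\omega$ and $J$. Thus $\sum_j(e_j\cdot\tau_j)\otimes\sigma+(e_j\cdot\sigma)\otimes\tau_j=0$ in $\Sigma\otimes_\R\Sigma$. Projecting the second factor to $\sigma^\perp$ gives $\sum_j(e_j\cdot\sigma)\otimes\tau_j=0$. The $e_j\cdot\sigma$ are linearly independent over $\R$, so $\tau_j=0$.
\end{proof}

\begin{lemma}\label{elliptic}
Let $\cO$ be as in \eqref{O}, let $\dot\sS$ be tangent to $\cO$, and let $\xi\ne0$ be a covector. If $\iota_\xi\dot\sS=0$, then $\dot\sS=0$.
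\end{lemma}

\begin{proof}
By equivariance we may assume that the base point has $E=1$. Then $\dot\sS$ comes from a variation $h$ of the Euclidean metric and a variation $\dot\sigma\perp\sigma$ of the spinor. On $\R^n$, consider metrics $g_t$ and unit spinors $\sigma_t$ with first variations $h\cos\langle\xi,x\rangle$ and $\dot\sigma\cos\langle\xi,x\rangle$.

The hypothesis says that, to first order in $t$, the coordinates are harmonic and $\Div\Phi(\sigma_t)=0$. By Lemma \ref{algebra}, $\sigma_t$ is parallel to first order. Hence $g_t$ is Ricci-flat to first order. In harmonic coordinates the linearized Ricci tensor is $\frac12|\xi|^2h\cos\langle\xi,x\rangle$, so $h=0$. Then $\dot\sigma\cos\langle\xi,x\rangle$ is constant, so $\dot\sigma=0$.
\end{proof}

\end{document}
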